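# Linear bounds in the irreducibility theorems of Ostrowski and Bertini

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be an absolutely irreducible integer form of degree $d$ and height $|F|$. We prove that the product of all primes modulo which $F$ is not absolutely irreducible is $O(|F|^{24d})$. The best known exponent, even for a single prime, was Ruppert's $d^2-1$, and linear growth is optimal. We also prove that a pencil of degree $d$ in characteristic zero has total order of reducibility at most $9(d-1)$, and that the classical bound $d^2-1$ is attained only for $d\le 3$. This answers a question of Vistoli and of Abhyankar, Heinzer and Sathaye.

## 1. Introduction

Throughout, $d\ge2$. Factorizations are taken over an algebraically closed field, and a form with a repeated factor counts as reducible.

### 1.1 Reduction modulo $p$

Let $F$ be an absolutely irreducible form with integer coefficients, and let $|F|$ be the largest absolute value of a coefficient. Call a prime $p$ *bad* if $F \bmod p$ is zero or reducible over $\overline{\mathbb F}_p$. Ostrowski [Os] proved that there are finitely many bad primes. The problem is to determine how large they can be.

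For plane curves of degree $d$, Ruppert [R1] proved that every bad prime satisfies
$$p\le d^{3d^2-3}\,|F|^{d^2-1}.$$
For polynomials of bidegree $(d_1,d_2)$ he obtained the exponent $2d_1d_2+d_2-1$ [R2], improving a result of Zannier [Za]. Gao and Rodrigues [GR] gave a version in terms of the Newton polygon. For dense polynomials all these exponents are quadratic in the degree.

Assuming Bouniakowsky's conjecture, Ruppert showed that the exponent must be at least $2d_1$. He expressed the belief that his upper bound is not optimal for $d_2\ge 2$, and improved it for $d_2=2$ (see [R2, §1]). We determine the order of growth of the optimal exponent.

**Theorem A.** *There is a constant $c(r,d)$ such that every absolutely irreducible form $F\in\mathbb Z[x_0,\dots,x_r]$ of degree $d$ satisfies*
$$\prod_{p\ \mathrm{bad}}p\ \le\ c(r,d)\,|F|^{24d}.$$
*For $r\ge2$ the exponent cannot be lowered below $d+1$, even in a bound for a single bad prime.*

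In bidegree $(d_1,d_2)$, the optimal exponent likewise lies between $\max(d_1,d_2)+1$ and $24(d_1+d_2)$; see §6. Our exponent is smaller than $d^2-1$ for all $d\ge25$. Unlike Ruppert's constant, $c(r,d)$ is not made explicit.

### 1.2 Families of plane curves

For a nonzero form $F$, let $\rho(F)+1$ be the number of distinct irreducible factors. Let $m(F)+1$ be the number of irreducible factors counted with multiplicity. Let $\mathbb P$ be the projective space of ternary forms of degree $d$, and let $\mathrm{Red}\subset\mathbb P$ be the locus of reducible forms.

Ruppert [R1] showed that in characteristic zero $\mathrm{Red}$ is cut out by equations of degree $d^2-1$. Hence a curve of degree $\delta$ in $\mathbb P$ that is not contained in $\mathrm{Red}$ meets it in at most $(d^2-1)\delta$ points. Theorem A is deduced from the following geometric statement.

**Theorem B.** *Let $B$ be a smooth connected complex projective variety, and let $\gamma:B\to\mathbb P$ be a morphism with $\gamma(B)\not\subset\mathrm{Red}$. Put $h=c_1(\gamma^*\mathcal O(1))$. For a prime divisor $E\subset B$, let $m_E=m(\gamma(t))$ for general $t\in E$. Then*
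$$(24d-1)\,h-\sum_E m_E\,E$$
*is pseudoeffective. In particular, if $B$ is a curve of any genus, then $\sum_{t\in B} m(\gamma(t))\le(24d-1)\deg h$.*

### 1.3 Pencils

Let $\mathcal P$ be a pencil of degree $d$ with irreducible general member. Write $\rho(\mathcal P)$ and $m(\mathcal P)$ for the sums of $\rho$ and $m$ over its members. The number $\rho(\mathcal P)$ is the *total order of reducibility*.

A quadratic bound for the number of reducible members goes back to Poincaré (see [BC]). The bound $\rho(\mathcal P)\le d^2-1$ is due to Lorenzini [Lo] and Vistoli [Vi]. Busé and Chèze [BC] strengthened it to $m(\mathcal P)\le d^2-1$. It is attained by a general pencil of conics and by the Hesse pencil of cubics. Whether it is optimal for larger $d$ is asked in [Vi, p. 254], [AHS, Question 1] and [BC].

Linear bounds were known in special cases. For the fibres of a polynomial, Stein [St] proved the bound $d-1$. For plane pencils with $d^2$ distinct base points, an Euler number count gives at most $3(d-1)$ reducible members (Cogolludo and Libgober [CL]; see also [Su]).

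**Theorem C.** *Let $\mathcal P$ be a pencil of hypersurfaces of degree $d$ in $\mathbb P^r$, over an algebraically closed field of characteristic zero, with irreducible general member. Then:*

1. $\rho(\mathcal P)\le m(\mathcal P)\le 9(d-1)$;
2. *if $d\ge4$, then $m(\mathcal P)<d^2-1$.*

The pencil spanned by $x^d-y^d$ and $y^d-z^d$ has $\rho=3(d-1)$, so (1) is optimal up to a factor of at most $3$.

The hypothesis on the characteristic is needed. Let $d$ be a power of the characteristic. The pencil spanned by $x^d-xz^{d-1}$ and $y^d-yz^{d-1}$ then has irreducible general member, and $d+1$ of its members are unions of $d$ lines.

### 1.4 The method

An instructive example appears in the work of Kohel, Roulleau and Sarti [KRS, §§4.1, 5.1]. They realize a configuration of twelve conics as the components of four members of a pencil of sextics with nine double base points. They study the resulting fibration on a base change where multisections split into sections. There the Euler number accounts for the reducible fibres, and the height pairing relates those fibres to the sections.

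Their pencil also shows why the count for transversal pencils does not generalize. Each of its reducible members contributes only $3<d-1$ to the Euler number, because the components meet mostly at singular base points.

We apply similar tools to an arbitrary family, taking the preimage of a general line as the multisection. We show that a reducible fibre with small Euler contribution forces a large local correction, in the sense of Shioda [Sh], to one of two heights. One height comes from the canonical class, and the other from the section created by the base change. Since heights are nonnegative, there cannot be many such fibres.

## 2. An inequality for one fibre

### 2.1 The model

Let $\gamma:B\to\mathbb P$ be as in Theorem B. We may assume that $\gamma$ is nonconstant. Let $W\subset B\times\mathbb P^2$ be the corresponding family of curves. It is flat over $B$ with geometrically integral generic fibre, so it is integral.

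We freely delete closed subsets of codimension at least $2$ from $B$, and write $B^\circ$ for what remains. This changes neither divisors nor divisor classes.

Over the local ring of a prime divisor of $B$, the normalization of $W$ is a normal two-dimensional scheme. It is singular for only finitely many prime divisors. Take the minimal resolutions of these schemes and spread them out. This gives a smooth variety $X$, birational to $W$, with a flat projective morphism $f:X\to B^\circ$ and a dominant morphism $\varphi:X\to\mathbb P^2$. If $B$ is a curve, $X$ is just the minimal resolution of the normalization of $W$.

The fibres of $f$ are connected. Let $g$ be the genus of the general fibre, and put
$$K=K_{X/B^\circ},\qquad H=\varphi^*\mathcal O(1),\qquad \tau=\frac{2g-2}{d},\qquad u=\tau+2,\qquad M=K-\tau H.$$
Then $\tau\ge-1$ and $u\ge1$, and $M$ has degree zero on fibres.

### 2.2 Local invariants

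Fix a prime divisor $E\subset B$ and a general point $t\in E$. By generic smoothness, the preimage in $X$ of a small disc transversal to $E$ at $t$ is a smooth surface. Intersection numbers in this section are taken on that surface.

Write the fibre over $t$ as $\Phi=\sum\mu_CC$, and put
$$R=\sum C,\qquad k_C=H\cdot C,\qquad v_C=-C^2.$$
Thus $\sum\mu_Ck_C=d$. By minimality of the resolution, $K\cdot C\ge0$ whenever $k_C=0$.

Let $n$ be the number of irreducible factors of multiplicity one in the form $\gamma(t)$. Let $w$ be $d$ minus the degree of the reduced curve defined by $\gamma(t)$. With $m=m(\gamma(t))$ and $\rho=\rho(\gamma(t))$, we have
$$m\le\rho+w,\qquad m\le n-1+2w. \tag{1}$$

At a general point of a factor of multiplicity one, $W\to B$ is smooth. So exactly one component $C$ of $\Phi$ dominates that factor. It has $\mu_C=1$ and maps birationally onto a plane curve of degree $k_C$. We call these $n$ components *simple*.

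For a real divisor $V$ supported on $\Phi$, put $\|V\|^2=-V^2$. By Zariski's lemma [BHPV, III.8], this form is positive semidefinite with kernel $\mathbb R\Phi$. A linear form $\ell$ on these divisors with $\ell(\Phi)=0$ therefore has a dual norm, given by
$$\|\ell\|_*^2=\max_V\big(2\ell(V)-\|V\|^2\big).$$
It satisfies $|\ell(V)|\le\|\ell\|_*\|V\|$.

For a simple component $C$, define
$$\ell_C(V)=(\text{coefficient of }C\text{ in }V)-\frac{H\cdot V}{d}.$$
This form vanishes on $\Phi$. We attach four more numbers to $E$:
$$e=\chi_{\rm top}(R)-(2-2g),\qquad z=H\cdot(\Phi-R),$$
$$q=\|V\mapsto M\cdot V\|_*^2,\qquad b=\sum_{C\text{ simple}}k_C\,\|\ell_C\|_*^2 .$$

**Lemma 2.1.** *For any disjoint sets $\mathcal A,\mathcal T$ of simple components,*
$$\sum_{C\in\mathcal A}k_C(u+1-k_C)+\frac34\sum_{C\in\mathcal T}v_C+2\tau z\ \le\ 2e+\frac32q .$$

*Proof.* Let $\iota$ be the sum of $C\cdot C'$ over unordered pairs of distinct components. Then $2\iota=\sum_Cv_C-\|R\|^2$.

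Each component satisfies $\chi_{\rm top}(C)\ge2-2p_a(C)=v_C-K\cdot C$. A point lying on $j$ components contributes at least $\binom j2\ge j-1$ to $\iota$. Hence
$$\chi_{\rm top}(R)\ge\sum_C v_C-K\cdot R-\iota .$$
We have $2g-2=K\cdot\Phi$ and $K\cdot(\Phi-R)=\tau z-M\cdot R$. It follows that
$$2e\ \ge\ \sum_Cv_C+\|R\|^2-2M\cdot R+2\tau z. \tag{2}$$

A simple component maps birationally onto a plane curve of degree $k_C$, so $2p_a(C)-2\le k_C(k_C-3)$. By adjunction,
$$v_C-M\cdot C=\tau k_C+2-2p_a(C)\ \ge\ k_C(u+1-k_C). \tag{3}$$

Let $T$ be the sum of the components in $\mathcal T$. Let $O$ be the sum of all components of $\Phi$ outside $\mathcal A\cup\mathcal T$. Distinct components meet nonnegatively, so $\sum_{C\le T}v_C\ge\|T\|^2$ and $\sum_{C\le O}v_C\ge\|O\|^2$.

By (2) and (3), the left side of the lemma minus $2e$ is therefore at most
$$\big(M\cdot R-\|R\|^2\big)+\big(M\cdot T-\tfrac14\|T\|^2\big)+\big(M\cdot O-\|O\|^2\big).$$
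For $c>0$ we have $M\cdot V-c\|V\|^2\le q/(4c)$. The three brackets are thus at most $q/4$, $q$ and $q/4$. ∎

**Proposition 2.2.** *We have*
$$u\,m\ \le\ 2e+\tfrac32q+\tfrac34u\,b+2u\,w-2\tau z.$$

*Proof.* By (1), it suffices to prove
$$u(n-1)+2\tau z\le2e+\tfrac32q+\tfrac34ub. \tag{4}$$
If $n=0$, this follows from Lemma 2.1 with both sets empty.

Otherwise choose a simple component $C_0$ of largest degree. Divide the other $n-1$ simple components into
$$\mathcal A=\{C: k_C\le u\},\qquad \mathcal T=\{C:k_C>u\}.$$
For $C\in\mathcal T$ we have $v_C>0$, because $\Phi$ has another component. We claim that
$$\sum_{C\in\mathcal T}\frac{k_C}{v_C}\le\frac94\,b. \tag{5}$$

Put $x_C=k_C/d$. Evaluating $\ell_C$ at $C$ gives
$$k_C\|\ell_C\|_*^2\ge(1-x_C)^2\,\frac{k_C}{v_C}.$$
This is at least $\frac49k_C/v_C$ if $x_C\le\frac13$.

By the choice of $C_0$, at most one $C\in\mathcal T$ has $x_C>\frac13$. For that component we also use the term of $b$ belonging to $C_0$. Since $\ell_{C_0}(C)=-x_C$ and $k_{C_0}\ge k_C$,
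$$k_C\|\ell_C\|_*^2+k_{C_0}\|\ell_{C_0}\|_*^2\ge\big((1-x_C)^2+x_C^2\big)\frac{k_C}{v_C}\ge\frac{k_C}{2v_C}.$$
This proves (5).

For $C\in\mathcal A$ we have $k_C(u+1-k_C)\ge u$, because $1\le k_C\le u$. For $C\in\mathcal T$, the inequality of arithmetic and geometric means gives
$$\frac34v_C+\frac u3\cdot\frac{k_C}{v_C}\ge\sqrt{uk_C}\ge u.$$
Add these $n-1$ inequalities, and apply Lemma 2.1 and (5). This gives (4). ∎

## 3. Global estimates

For $\mathbb Q$-divisor classes on $B$, write $\alpha\preceq\beta$ if $\beta-\alpha$ is pseudoeffective. When $B$ is a curve, this means $\deg\alpha\le\deg\beta$.

The first lemma expresses the nonnegativity of heights. Over a curve it follows from the Hodge index theorem. In general it is essentially a special case of Moriwaki's relative Bogomolov inequality [Mo]. We include a proof, based on the theta divisor argument of Faltings [Fa].

**Lemma 3.1.** *Let $\pi:S\to B^\circ$ be finite and surjective, and let $p:Y\to S$ be projective. Assume that $S$ and $Y$ are smooth and irreducible, and that the generic fibre of $p$ is a geometrically connected curve. Let $D$ be a $\mathbb Q$-divisor on $Y$ of degree zero on that curve.*

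*For a prime divisor $E'\subset S$, let $c_{E'}$ be the squared dual norm of $V\mapsto D\cdot V$ on the fibre over a general point of $E'$. Then*
$$\sum_{E'}c_{E'}\,\pi_*E'\ \preceq\ -\pi_*p_*(D^2).$$

*Proof.* We first show that the right side is pseudoeffective. We may assume that $D$ is integral.

Over a finite extension of $\mathbb C(S)$, the generic fibre carries a line bundle $\theta$ with no cohomology. The classes $\xi\in\mathrm{Pic}^0$ such that $\theta\otimes\xi$ has no cohomology form an open neighbourhood of $0$.

This neighbourhood contains $jD$ for infinitely many $j>0$. Indeed, the Zariski closures of $\{jD:j\ge j_0\}$ stabilize as $j_0$ grows. The stable set is invariant under translation by $\pm D$, so it contains $0$.

Push $\theta$ forward to the original generic fibre, and extend it to a torsion-free coherent sheaf $\mathcal N$ on $Y$. For the above values of $j$:

- $p_*\mathcal N(jD)=0$;
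- $R^1p_*\mathcal N(jD)$ is a torsion sheaf, so its first Chern class is effective;
- the higher direct images are supported in codimension at least $2$.

By Grothendieck–Riemann–Roch, this effective class equals
$$-\tfrac12\operatorname{rk}(\mathcal N)\,j^2\,p_*(D^2)+j\alpha+\beta,$$
where $\alpha,\beta$ do not depend on $j$. Apply $\pi_*$, divide by $j^2$, and let $j\to\infty$. This gives $0\preceq-\pi_*p_*(D^2)$.

Only finitely many $c_{E'}$ are nonzero. For each of them, the function $2D\cdot V+V^2$ attains its maximum $c_{E'}$ at a rational divisor $V$. By averaging, we may take $V$ invariant under the monodromy along $E'$, which permutes the components of the fibre. Then $V$ is the restriction of a $\mathbb Q$-divisor $V_{E'}$ on $Y$ lying over $E'$. We get
$$p_*\Big(\big(D+\textstyle\sum V_{E'}\big)^2\Big)=p_*(D^2)+\sum c_{E'}E'.$$
Now apply the first part to $D+\sum V_{E'}$. ∎

Write $\mathbf e=\sum_Ee_EE$, and define $\mathbf m,\mathbf w,\mathbf z,\mathbf q,\mathbf b$ in the same way. All these sums are finite. Put
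$$\lambda=c_1\big(f_*\mathcal O(K)\big),\qquad\kappa=f_*(K^2),\qquad a=f_*(K\cdot H).$$
We have $f_*(H\cdot f^*h)=dh$. We also have $f_*(H^2)=h$, since passing through a given point is a linear condition on forms.

**Proposition 3.2.** *The following relations hold.*

1. $\mathbf w\preceq2(d-1)h$.
2. $\lambda\preceq gh$ and $a\preceq(2d-3)h$.
3. $\mathbf e$ *is numerically equivalent to* $12\lambda-\kappa$.
4. $-\kappa\preceq4(a+h)$.
5. $\mathbf q\preceq-f_*(M^2)=-\kappa+2\tau a-\tau^2h$.
6. $\mathbf b+\mathbf z\preceq a+h/d$.

*Proof.* **(1)** Restrict the forms to a general line. The resultant of the two partial derivatives of the resulting binary form is a nonzero section of $\gamma^*\mathcal O(2d-2)$.

At a general point of $E$, these derivatives have a common factor of degree at least $w_E$. Their Sylvester matrix then has corank at least $w_E$. So the section vanishes along $E$ to order at least $w_E$.

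**(2)** By adjunction, $\omega_{W/B}$ is the restriction of $\gamma^*\mathcal O(1)\boxtimes\mathcal O(d-3)$. Its direct image on $B$ is $H^0(\mathbb P^2,\mathcal O(d-3))\otimes\gamma^*\mathcal O(1)$.

The trace map embeds the direct image of $\mathcal O(K)$ on $W$ into $\omega_{W/B}$. Hence $f_*\mathcal O(K)\otimes\gamma^*\mathcal O(-1)$ is a subsheaf of rank $g$ of a trivial bundle. Taking determinants shows that $gh-\lambda$ is effective.

Moreover,
$$K\sim(d-3)H+f^*h-Q+Q',$$
where $Q$ is effective and comes from the conductor, and $Q'$ is exceptional over $W$. The class $f_*(H\cdot Q)$ is effective because $H$ is base point free, and $f_*(H\cdot Q')=0$. Therefore $a\preceq(d-3)h+dh$.

**(3)** Let $\Gamma\subset B^\circ$ be a general complete intersection curve, or $\Gamma=B$ if $\dim B=1$. Then $X_\Gamma=f^{-1}(\Gamma)$ is a smooth projective surface.

Put $\epsilon=(g-1)(g(\Gamma)-1)$. The standard formulas for fibred surfaces [BHPV, III.11 and III.18] give
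$$\mathbf e\cdot\Gamma=\chi_{\rm top}(X_\Gamma)-4\epsilon,\qquad\kappa\cdot\Gamma=K_{X_\Gamma}^2-8\epsilon,\qquad\lambda\cdot\Gamma=\chi(\mathcal O_{X_\Gamma})-\epsilon.$$
Noether's formula now gives $(\mathbf e+\kappa-12\lambda)\cdot\Gamma=0$. Complete intersection curves span the space of numerical curve classes, so (3) follows.

**(4)** Put $N=K+2H$. We must show that $f_*(N^2)=\kappa+4a+4h$ is pseudoeffective.

For general linear forms $l_0,l_1$, pull back the section $l_0\,dl_1-l_1\,dl_0$ of $\Omega^1_{\mathbb P^2}(2)$ and apply the natural map $\Omega^1_X\to\mathcal O(K)$. This gives a nonzero section of $\mathcal O(N)$. Let $P$ be a component of its divisor, of multiplicity $j$. It suffices to show that $0\preceq f_*(N\cdot P)$.

Suppose first that $P$ does not dominate $B$. It is enough to check that $N\cdot C\ge0$ for every fibre component $C$ as in §2.2. If $k_C=0$, this holds by minimality. If $k_C\ge1$, it holds because $K\cdot C=2p_a(C)-2+v_C\ge-2$.

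Suppose now that $P$ dominates $B$. Each of the line bundles
$$\mathcal O(N-jP)|_P,\qquad\mathcal O(H)|_P,\qquad\mathcal O(K+P)|_P$$
has a nonzero section. This is clear for the first two. For the third, the composite
$$\mathcal O(-P)|_P\to\Omega_X^1|_P\to\mathcal O(K)|_P$$
is nonzero, because $P$ is generically étale over $B$. The claim follows from the identity
$$(j+1)N=(N-jP)+j(K+P)+2jH.$$

**(5)** Apply Lemma 3.1 with $S=B^\circ$, $Y=X$ and $D=M$.

**(6)** Let $L\subset X$ be the preimage of a general line. It is smooth and irreducible by Bertini's theorem.

There are finitely many $E$ over which $f$ is not smooth or the plane curve is reducible. Over a general point of each such $E$, we may assume that $L$ meets $R$ transversally at smooth points of $R$. It then meets each component $C$ in exactly $k_C$ points. After shrinking $B^\circ$, the map $\pi:L\to B^\circ$ is finite of degree $d$.

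The product $X\times_{B^\circ}L$ is integral, since it is flat over $L$ with geometrically integral generic fibre. Let $Y$ be a resolution of its normalization that is an isomorphism over the smooth locus. Let $p:Y\to L$ and $\psi:Y\to X$ be the projections. Let $\Delta\subset Y$ be the strict transform of the diagonal section.

We compute the conormal bundle of $\Delta$ at a general point of any prime divisor of $L$. There are two cases.

- If $f$ is smooth at that point, then the fibre product is smooth there, and the conormal bundle is $\mathcal O(K)|_L$.
- Otherwise the point lies on a fibre component of multiplicity $\mu\ge2$. Choose local analytic coordinates $(x,y,\xi)$ on $X$, with $\xi\in\mathbb C^{\dim B-1}$, such that $f=(y^\mu,\xi)$ and $L=\{x=0\}$. The fibre product is $\{y^\mu=y'^\mu\}$, and its normalization is a disjoint union of $\mu$ smooth sheets. On the sheet $y=y'$ we have $\Delta=\{x=0\}$. So the conormal bundle is generated by $dx$, whereas $\mathcal O(K)$ is generated by $dx/y^{\mu-1}$.

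Thus, after shrinking $B^\circ$, the divisor $\Delta$ is a section of $p$ and
$$-\pi_*p_*(\Delta^2)=a-\mathbf z.$$
The projection formula gives
$$\pi_*p_*(\Delta\cdot\psi^*H)=h,\qquad\pi_*p_*\big((\psi^*H)^2\big)=dh.$$
So $D=\Delta-\frac1d\psi^*H$ has degree zero on the fibres of $p$, and
$$-\pi_*p_*(D^2)=a-\mathbf z+h/d.$$

Now let $t$ be a general point of a divisor $E$ with $b_E\neq0$, and let $C$ be a simple component over $t$. The map $\pi$ is étale at each of the $k_C$ points of $L\cap C$. Over a neighbourhood of such a point, $Y$ is a copy of the original family, and $\Delta$ meets the copy of $C$ transversally. On this fibre the form $V\mapsto D\cdot V$ is therefore exactly $\ell_C$.

Hence the coefficient of $E$ in $\sum c_{E'}\pi_*E'$ is at least $b_E$. Lemma 3.1 gives (6). ∎

## 4. Proof of Theorem B

We use Proposition 3.2 throughout. It gives $a+h\preceq2(d-1)h$. Also $2g=(u-2)d+2$ and $\tau\ge-1$. We obtain
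$$
\begin{aligned}
2\mathbf e&\preceq\big(24g+16(d-1)\big)h=\big(12ud-8(d-1)\big)h,\\
\mathbf q&\preceq4(a+h)+2\tau a-\tau^2h=2u(a+h)-\tau uh\preceq4ud\,h,\\
\mathbf b&\preceq2(d-1)h,\\
\mathbf w&\preceq2(d-1)h,\\
-2\tau\mathbf z&\preceq2\mathbf z\preceq4(d-1)h.
\end{aligned}
$$
Multiply Proposition 2.2 by $E$ and sum over all prime divisors. This gives
$$u\,\mathbf m\preceq\Big(18ud+\tfrac{11}2u(d-1)-4(d-1)\Big)h\preceq u(24d-1)h.$$
Dividing by $u$ proves the theorem. ∎

## 5. Proof of Theorem C

By the Lefschetz principle we may work over $\mathbb C$. There are finitely many reducible members. By Bertini's theorem, restriction to a general plane preserves their factorization types and the irreducibility of one further member. So we may assume $r=2$. We are then in the setting of §2 with $B=\mathbb P^1$ and $\deg h=1$. We identify divisors on $B$ with their degrees.

Blow up the base points of the pencil successively, including the infinitely near ones. Let $s$ be their number, $\nu_i\ge1$ their multiplicities, and $G_i$ the total transforms of the exceptional curves.

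An exceptional $(-1)$-curve of this blow-up is one of the $G_i$, and so has positive degree $\nu_i$ over $\mathbb P^1$. Hence no $(-1)$-curve is contracted to a point of $W$, and the resulting surface is $X$. We have
$$\Phi\sim dH-\sum\nu_iG_i,\qquad K\sim-3H+\sum G_i+2\Phi.$$
The relations $\Phi^2=0$ and $K\cdot\Phi=\tau d$ give
$$\sum\nu_i^2=d^2,\qquad s\le\sum\nu_i=(u+1)d. \tag{6}$$

Since $X\to\mathbb P^2$ is birational, the fibre components with $k_C>0$ are the strict transforms of the factors, with the same multiplicities. Thus $\mathbf z=\mathbf w$.

We have $\chi_{\rm top}(X)=s+3$ and $M^2=(u+1)^2-s$. Additivity of the Euler number and Proposition 3.2 give
$$\mathbf e=s+3+2(u-2)d,\qquad\mathbf q\le s-(u+1)^2,\qquad\mathbf b+\mathbf w\le2(d-1). \tag{7}$$

Finally, omit one component from each fibre. By Zariski's lemma, the remaining components are linearly independent in $\Phi^\perp/\mathbb R\Phi$. This space has dimension $s-1$, since $X$ has Picard number $s+1$. Therefore
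$$\rho(\mathcal P)\le s-1. \tag{8}$$

**Part (1).** If $u<3$, then (1), (6), (7) and (8) give
$$m(\mathcal P)\le s-1+2(d-1)<6d-3\le9(d-1).$$

Suppose $u\ge3$. By (6) and (7),
$$
\begin{aligned}
2\mathbf e+\tfrac32\mathbf q&\le\tfrac72(u+1)d+6+4(u-2)d-\tfrac32(u+1)^2\\
&=\tfrac{15}2u(d-1)-\tfrac32u(u-3)-\tfrac92(d-1).
\end{aligned}
$$
Sum Proposition 2.2 over all fibres, using $2u-2\tau=4$ and $\mathbf b\le2(d-1)-\mathbf w$. We get
$$u\,m(\mathcal P)\le9u(d-1)-\tfrac32u(u-3)-\tfrac92(d-1)+\big(4-\tfrac34u\big)\mathbf w.$$
The last term is at most $\frac74\mathbf w\le\frac72(d-1)$. Hence $m(\mathcal P)\le9(d-1)$.

**Part (2).** Busé and Chèze [BC, §2] prove that $m(\mathcal P)+\mathbf w\le d^2-1$ for every plane pencil in characteristic zero with irreducible general member. Suppose that $m(\mathcal P)=d^2-1$. Then $\mathbf w=0$, so all members are reduced and $\rho(\mathcal P)=d^2-1$.

By (6) and (8), we have $s=d^2$, all $\nu_i=1$, and $u+1=d$. Then (7) gives $\mathbf q=0$ and $\mathbf e=3(d-1)^2$.

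Consider a member with $n\ge2$ factors. Apply Lemma 2.1 with $\mathcal A$ the set of all its simple components and $\mathcal T=\emptyset$. Since $n\le d$, we get
$$2e\ge\sum k_C(d-k_C)\ge n(d-1)\ge d(n-1).$$
For the other members, the same lemma gives $e\ge0$. Summing over all members yields
$$d(d^2-1)\le6(d-1)^2.$$
This is equivalent to $(d-2)(d-3)\le0$, so $d\le3$. ∎

## 6. Proof of Theorem A

Regard $\mathbb P$ as a scheme over $\mathbb Z$. Let $\mathrm{Red}$ be the union of the images of the multiplication maps from pairs of forms of degrees $j$ and $d-j$, for $0<j<d$. These maps are proper, so $\mathrm{Red}$ is closed. In every characteristic, its geometric points are exactly the reducible forms.

### 6.1 Reduction to primitive ternary forms

Since $d\ge2$, an absolutely irreducible $F$ has $r\ge2$. For a general $(r+1)\times3$ matrix $A$, the ternary form $F(Ay)$ is irreducible by Bertini's theorem.

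Fix equations for $\mathrm{Red}$ over $\mathbb Q$. One of them, evaluated at the coefficients of $F(Ay)$, is a nonzero polynomial in the entries of $A$. Its degree is bounded in terms of $d$. It is therefore nonzero at some integer matrix whose entries are bounded in terms of $d$.

For this matrix, $F(Ay)$ is absolutely irreducible and has height $O_{r,d}(|F|)$. Every prime that is bad for $F$ is bad for $F(Ay)$. So we may assume $r=2$.

The product of the primes dividing the content of $F$ is at most that content. So we may also assume that $F$ is primitive. It then defines a point of $\mathbb P(\mathbb Q)\setminus\mathrm{Red}$ of logarithmic height $\log|F|$.

### 6.2 The upper bound

We prove the following statement by Noetherian induction on closed subsets $V\subset\mathbb P_{\mathbb Q}$:

> There is a constant $c_V$ such that $\sum_{p\text{ bad}}\log p\le24d\log|F|+c_V$ for every primitive $F$ defining a point of $V(\mathbb Q)\setminus\mathrm{Red}$.

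We may assume that $V$ is irreducible, of positive dimension, and not contained in $\mathrm{Red}$. We may also assume that $V(\mathbb Q)$ is dense in $V$, so that $V$ is geometrically irreducible.

Choose a projective resolution $\gamma:B\to V$ over $\mathbb Q$ such that $\gamma^{-1}(\mathrm{Red})$ is the support of a reduced divisor $\Theta$, possibly zero. Every geometric component $E$ of $\Theta$ has $m_E\ge1$. By Theorem B, the class $(24d-1)h-\Theta$ is pseudoeffective.

The class $h$ is big, because $\gamma$ is birational onto $V$. Hence $24d\,h-\Theta$ is big. Some positive multiple of it is therefore linearly equivalent to an effective divisor $\Xi$. We may take $\Xi$ over $\mathbb Q$, since taking global sections commutes with field extension.

Weil heights are functorial, additive and invariant under linear equivalence up to bounded functions. The height of an effective divisor is bounded below away from its support [HS, B.3]. So if $P\in B(\mathbb Q)\setminus\Xi$ and $\gamma(P)=[F]$ with $F$ primitive, then
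$$\operatorname{ht}_\Theta(P)\le24d\log|F|+O_V(1). \tag{9}$$

Choose an integer $N_V\geq1$ such that $B$, $\gamma$ and $\Theta$ extend over $\mathbb Z[1/N_V]$ to a projective scheme, a morphism to $\mathbb P$, and an effective Cartier divisor. After enlarging $N_V$, the support of this divisor is the preimage of $\mathrm{Red}$.

Every $P\in B(\mathbb Q)\setminus\Theta$ extends to a section of this model. If $p\nmid N_V$ is bad for $F$, then the section meets $\Theta$ modulo $p$. A local equation of $\Theta$ then has $p$-adic valuation at least $1$ at $P$. So the local height of $P$ at $p$, with respect to $\Theta$, is at least $\log p$.

The local heights at the other primes not dividing $N_V$ are nonnegative. Those at the finitely many remaining places are bounded below, because $\Theta$ is effective. The local heights sum to $\operatorname{ht}_\Theta(P)+O_V(1)$ [HS, B.8]. Hence
$$\sum_{p\text{ bad}}\log p\le\operatorname{ht}_\Theta(P)+O_V(1), \tag{10}$$
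where the primes dividing $N_V$ are absorbed in the constant.

Inequalities (9) and (10) prove the statement outside a proper closed subset of $V$. That subset is the union of $\gamma(\Xi)$ and the locus over which $\gamma$ is not an isomorphism. The induction hypothesis applies to it.

Taking $V=\mathbb P_{\mathbb Q}$ proves the upper bound. Homogenizing a polynomial of bidegree $(d_1,d_2)$ gives the exponent $24(d_1+d_2)$.

### 6.3 The lower bound

The following is an unconditional variant of the examples in [R2, §4]. Fix $d_1,d_2\ge1$. Let $p$ be a large prime, and put $N=\lfloor p^{1/(d_1+1)}\rfloor+1$. Then $N^{d_1}\le p<N^{d_1+1}$.

The expansion of $p$ in base $N$ gives a polynomial $\beta(x)$ of degree $d_1$, with coefficients in $[0,N-1]$, such that $\beta(N)=p$. Consider
$$G(x,y)=\beta(x)+(x-N)\,y^{d_2}.$$
As a polynomial in $y$ over $\overline{\mathbb Q}[x]$, it is primitive, and its reciprocal polynomial is Eisenstein at $x-N$. So $G$ is absolutely irreducible.

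Modulo $p$, it has the proper factor $x-N$. Its height is $N$, and
$$p\ge(N-1)^{d_1+1}\ge\big(|G|/2\big)^{d_1+1}.$$
Letting $p\to\infty$, and exchanging the variables if necessary, shows that the exponent in bidegree $(d_1,d_2)$ is at least $\max(d_1,d_2)+1$.

For $(d_1,d_2)=(d,1)$, the homogenization of $G$ has degree $d$. So the exponent in Theorem A is at least $d+1$. ∎

## References

[AHS] S. S. Abhyankar, W. J. Heinzer, A. Sathaye, *Translates of polynomials*, in: A Tribute to C. S. Seshadri, Birkhäuser, 2003; arXiv:1508.07385.

[BC] L. Busé, G. Chèze, *On the total order of reducibility of a pencil of algebraic plane curves*, J. Algebra 341 (2011); arXiv:0812.4706.

[BHPV] W. Barth, K. Hulek, C. Peters, A. Van de Ven, *Compact Complex Surfaces*, 2nd ed., Springer, 2004.

[CL] J. I. Cogolludo, A. Libgober, *Free quotients of fundamental groups of smooth quasi-projective varieties*, arXiv:1904.00969.

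[Fa] G. Faltings, *Calculus on arithmetic surfaces*, Ann. of Math. 119 (1984), 387–424.

[GR] S. Gao, V. M. Rodrigues, *Irreducibility of polynomials modulo $p$ via Newton polytopes*, J. Number Theory 101 (2003), 32–47.

[HS] M. Hindry, J. H. Silverman, *Diophantine Geometry: An Introduction*, Springer, 2000.

[KRS] D. Kohel, X. Roulleau, A. Sarti, *A special configuration of 12 conics and generalized Kummer surfaces*, arXiv preprint, April 2020.

[Lo] D. Lorenzini, *Reducibility of polynomials in two variables*, J. Algebra 156 (1993), 65–75.

[Mo] A. Moriwaki, *Relative Bogomolov's inequality and the cone of positive divisors on the moduli space of stable curves*, J. Amer. Math. Soc. 11 (1998), 569–600.

[Os] A. Ostrowski, *Zur arithmetischen Theorie der algebraischen Grössen*, Nachr. Ges. Wiss. Göttingen (1919), 279–298.

[R1] W. Ruppert, *Reduzibilität ebener Kurven*, J. Reine Angew. Math. 369 (1986), 167–191.

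[R2] W. Ruppert, *Reducibility of polynomials $f(x,y)$ modulo $p$*, J. Number Theory 77 (1999), 62–70; arXiv:math/9808021.

[Sh] T. Shioda, *On the Mordell–Weil lattices*, Comment. Math. Univ. St. Pauli 39 (1990), 211–240.

[St] Y. Stein, *The total reducibility order of a polynomial in two variables*, Israel J. Math. 68 (1989), 109–122.

[Su] H. Suluyer, *Curves in high degree plane pencils with bounded degree components*, arXiv:2606.27890.

[Vi] A. Vistoli, *The number of reducible hypersurfaces in a pencil*, Invent. Math. 112 (1993), 247–262.

[Za] U. Zannier, *On the reduction modulo $p$ of an absolutely irreducible polynomial $f(x,y)$*, Arch. Math. 68 (1997), 129–138.
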